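# Planar graphs have quasi-polynomial angular resolution

Claude

*Autonomous unpublished manuscript*

**Abstract.** Malitz and Papakostas proved that every planar graph of maximum degree $d$ has a crossing-free straight-line drawing with all angles at least $e^{-O(d)}$. They left open whether the exponential dependence on $d$ is necessary. We show that it is not: all angles can be made at least $\exp(-O(\log^4 d))$. The same drawing uses only $\exp(O(\log^4 d))$ slopes, improving the exponential bound of Keszegh, Pach and Pálvölgyi.

## 1. Introduction

All drawings in this paper are crossing-free and straight-line. The *angular resolution* of a drawing is the smallest angle between two edges with a common endpoint.

**Previous results.** Answering a question of Formann et al. [3], Malitz and Papakostas [9] used circle packings to obtain angular resolution $\Omega(7^{-d})$ for planar graphs of maximum degree $d$. They raised the problem of whether an exponential bound is tight, and theirs has remained the best general lower bound. Garg and Tamassia [4] constructed graphs that force an angle of size $O(\sqrt{\log d}/d^{3/2})$. Miyata [10] improved this to $O((\log d)^\delta/d^{3/2})$ for every $\delta>0$. Polynomial lower bounds are known for special classes, such as outerplanar graphs and planar 3-trees [4, 9].

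Keszegh, Pach and Pálvölgyi [7] rounded a circle packing to nested grids and obtained drawings with $2^{O(d)}$ slopes. This is still the best general bound (see [1]). For planar partial 3-trees, $O(d^5)$ slopes suffice [6].

**Theorem 1.** *There is an absolute constant $C$ with the following property. For $d\ge2$ put $B=\exp(C\log^4d)$. Every planar graph of maximum degree at most $d$ has a drawing in which*

1. *the angular resolution is at least $1/B$;*
2. *the lengths of any two edges with a common endpoint differ by a factor of at most $B$;*
3. *at most $B$ slopes occur.*

Thus the exponential bound is not tight. We do not obtain a polynomial bound, and our proof does not give an efficient algorithm.

**Method.** The idea of [7] is to give each vertex its own scale by means of a packing, and to round it to a grid of that scale. The cost is polynomial in the largest ratio of adjacent radii. For circle packings this ratio is bounded by the ring lemma [12], and it can really be exponential [5]: the neighbours of a disk can shrink geometrically towards a point of its boundary.

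We therefore deform the packing, giving each vertex a slightly different radius towards each neighbour. In effect we cut narrow V-shaped notches into its disk. A notch with walls of slope $d^2$ is too narrow for a chain of $d$ disks to descend far into it, so the neighbour at its tip cannot be very small. Choosing the tips in binary-search order controls all neighbours in $O(\log d)$ rounds.

Notches also create new corners between large disks, where small disks could accumulate. A second family of notches closes these corners. All slopes change slowly from scale to scale, which prevents three large disks from meeting.

We prove a ring lemma for the deformed packings and deduce their existence by Brouwer degree. Topological existence proofs for packings go back to Thurston [14] and, for flexible shapes, to Schramm [13].

## 2. Deformed packings

Until Section 6, $G$ is a simple plane triangulation with $n\ge4$ vertices and maximum degree at most $d$. We assume that $d$ exceeds a sufficiently large absolute constant. All implied constants are absolute, and "face" means bounded face. Put
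$$S=d^2,\qquad L=\operatorname{arsinh}S,\qquad \varepsilon=10^{-4},\qquad m=\lceil 2L/\varepsilon\rceil .$$
For a real parameter $P\ge d^{100}$ put
$$\eta=P^{-1/10},\quad N=P^{50},\quad Q=P^{200},\quad M=P^{m+100},\quad J=M^{14},\quad \Lambda=J^{6m+8},\quad K=\Lambda^{3+\log_2d}.$$
For $P=d^{100}$ we have $\log K=O(\log^4d)$.

A *configuration* consists of a drawing $(p_v)$ of $G$, with the given faces and orientation, and of radii $r_v>0$. The three outer vertices have radius $1$. One of them is at the origin and another is on the positive horizontal axis. Configurations form an open set $\mathcal X\subset\mathbb R^{3n-6}$.

The *link* of $w$ consists of the edges opposite to $w$ in the faces containing $w$. It is a cycle if $w$ is inner, and otherwise a path joining the other two outer vertices. Walks in a link never reverse direction. The *weight* of a walk is the sum of the radii of its vertices. For an edge $e=yz$ we write $|e|=r_y+r_z$.

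### Reaches

List the neighbours of $w$ in link order as $y_0,y_1,\dots$. Give them the *levels*
$$\ell_w(y_0)=1,\qquad \ell_w(y_i)=2+\lfloor\log_2d\rfloor-\nu_2(i)\quad(i\ge1),$$
where $\nu_2$ is the 2-adic valuation. Every link path joining two distinct vertices of equal level contains a vertex of smaller level.

The *static reach* of a neighbour $y$ is $h_w(y)=r_w\Lambda^{-\ell_w(y)}$. For each face $wyu$, the vertex $y$ also has the *contact reach* $\min(r_w,r_u)/Q$ *due to $u$*. Let $H_w(y)$ be the largest of these reaches. Then $H_w(y)\le r_w/Q$.

### Slopes

Let $e$ be a directed edge of the link of $w$, and let $\bar e$ be its reverse. Let $\lambda(z,e)$ be the least weight of a link walk that starts at $z$ and ends by traversing $e$, or $\infty$ if there is none. With $\chi(x)=\max(0,\min(1,2-x))$, define
$$f_\tau(e)=\max_z\ \chi\!\left(\frac{\tau}{H_w(z)}\right)\chi\!\left(\frac{\lambda(z,e)}{\tau}\right),\qquad F_\tau(e)=f_\tau(e)-f_\tau(\bar e).$$
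We say that $z$ *pushes* $e$ at scale $\tau$ if its term is positive, that is, if $H_w(z)>\tau/2$ and $\lambda(z,e)<2\tau$.

The *scales of $w$* are the numbers $r_wP^{-k}$, $k\ge1$. To define $\sigma_w(e)$, start from $0$ and process these scales in decreasing order. At scale $\tau$, add $\varepsilon F_\tau(e)$ and truncate the result to $[-L,L]$. We have $\sigma_w(\bar e)=-\sigma_w(e)$, and the following facts are immediate.

**(F1)** $F_\tau(e)=0$ for $\tau\le|e|/2$, so the process stabilises. If $|e|\ge4r_w/Q$, then $\sigma_w(e)=0$.

**(F2)** If some $z$ has $\lambda(z,e)\le\tau$ and $H_w(z)\ge\min(\tau,r_w/Q)$, then $F_\tau(e)\ge0$.

**(F3)** If a link walk of weight $W$ begins with $e$ and ends with $e'$, then $F_\tau(e)-F_\tau(e')\le2W/\tau$. Indeed, $\lambda(z,e')\le\lambda(z,e)+W$ and $\lambda(z,\bar e)\le\lambda(z,\bar e')+W$.

**(F4)** $\sigma_w(e)-\sigma_w(e')\le\varepsilon\sum_\tau\max(0,F_\tau(e)-F_\tau(e'))$, since truncation is monotone and 1-Lipschitz.

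### The packing equations

Let $\theta_e$ be the angle at $w$ of the face spanned by $w$ and $e$. For a counterclockwise link edge $e$ put
$$\Delta(e)=\sinh(\sigma_w(e))\min(r_w\theta_e,2|e|).$$
Let $\mu_w=\sum_e\Delta(e)/(2\pi r_w)$ if $w$ is inner, and $\mu_w=0$ otherwise. Define $b_w$ on the neighbours of $w$ by $b_w(y_0)=0$ and
$$b_w(z)-b_w(y)=\Delta(e)-\mu_wr_w\theta_e\qquad(e=yz\text{ counterclockwise}).$$
For inner $w$ these increments sum to zero, so the definition is consistent. By (F1), $\sum_e|\Delta(e)|\le8dSr_w/Q$. Hence
$$|b_w|\le Pr_w/Q,\qquad|\mu_w|\le P/Q.\tag{1}$$

A configuration is a *$P$-packing* if every edge $uw$ satisfies
$$|p_u-p_w|=r_u+r_w+b_u(w)+b_w(u).\tag{2}$$

In a $P$-packing, each edge $e$ has length between $0.99|e|$ and $1.01|e|$. Consequently all radii are at most $3$, and $r_w\theta_e\le2|e|$ for every edge of the link of $w$. In particular, the whole link has weight at least $r_w$. Also, for every directed link edge $e=yz$,
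$$b_w(z)-b_w(y)=\big(\sinh\sigma_w(e)+O(P/Q)\big)\,r_w\theta_e.\tag{3}$$

**Proposition 2 (ring lemma).** *In every $P$-packing, $r_y\ge r_w/K$ whenever $y$ and $w$ are adjacent.*

Sections 3 and 4 prove this. In both sections we fix a $P$-packing.

## 3. Local estimates

**Lemma 3.** *Suppose a walk in the link of $w$ has first edge $e$ and last edge $e'\ne e$, and its interior vertices have total radius at most $P^2\min(|e|,|e'|)$. Then $\sigma_w(e')\ge\sigma_w(e)-1/10$.*

*Proof.* Reversing the walk if necessary, assume $|e|\ge|e'|$. We estimate the sum in (F4). Scales $\tau\le|e'|/2$ contribute nothing. The walk has weight at most $3P^2|e|$, so by (F3) the scales $\tau\ge3P^2|e|$ contribute at most $4$ in total.

Suppose $2P^2|e'|\le\tau\le|e|/(2Q)$, and write $e=uy$. Then $r_y\le P^2|e'|\le|e|/2$, so $r_u\ge Q\tau$ and $H_w(y)\ge\min(\tau,r_w/Q)$. Also $\lambda(y,e')\le\tau$. Hence $F_\tau(e')\ge0=F_\tau(e)$ by (F1) and (F2).

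At most $206$ scales remain, and each contributes at most $2$. Finally, $416\varepsilon<1/10$. ∎

Define the nondecreasing functions
$$\beta(g)=2\arctan e^g,\qquad\alpha(g)=\min(\pi,2\beta(g)).$$
Then $\cot\beta(g)=-\sinh g$ and $\beta(g)+\beta(-g)=\pi$. For $|g|\le L$ we have $\beta(g)\ge\sin\beta(g)\ge1/(2S)$.

Let $g,g'\in[-L,L]$ satisfy $g+g'\ge-\gamma$, where $0\le\gamma\le1/10$. Then
$$\beta(g)+\beta(g')\ge\pi-\gamma,\qquad\alpha(g)+\beta(g')\ge\pi+\frac1{4S}.\tag{4}$$
The first inequality holds because $\beta$ is 1-Lipschitz. The second follows from $\beta(g')\ge1/(2S)$ if $\alpha(g)=\pi$. Otherwise it follows from $\beta(g')\ge\pi-\beta(g+\gamma)\ge\pi-e^\gamma\beta(g)$.

**Lemma 4.** *Let $wyu$ be a face with $r_u\le\sqrt Q\,r_w$ and $r_y\le\eta^2\min(r_w,r_u)$. Its angle $\psi$ at $y$ is at least $\alpha(\sigma_w(yu))-O(\eta)$.*

*Proof.* Write $\sigma=\sigma_w(yu)$, $\theta=\theta_{yu}$ and $\rho=\min(r_w,r_u)$. Note that $r_w\theta=O(\rho)$. Let $l_1,l_2,l_3$ be the lengths of $wy,yu,wu$. By (1)–(3),
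$$l_1+l_2-l_3=-r_w\theta\sinh\sigma+O(\eta^2\rho).\tag{5}$$
If $\sigma\ge0$, the law of cosines gives
$$1+\cos\psi\le\frac{2(l_1+l_2-l_3)}{\min(l_1,l_2)}=O(\eta^2),$$
so $\psi\ge\pi-O(\eta)$.

If $\sigma<0$, then $r_u<4r_w/Q$ by (F1). Therefore
$$l_1+l_2-l_3=l_2(1+\cos\psi+O(P/Q)),\qquad r_w\theta=l_2(\sin\psi+O(P/Q)).$$
With $\beta=\beta(\sigma)<\pi/2$, equation (5) becomes $1+\cos\psi=\cot\beta\sin\psi+O(\eta^2)$. Equivalently, $\sin(\psi-\beta)=(1+O(\eta^2))\sin\beta$. Hence $\psi\ge2\beta-O(\eta)$. ∎

**Lemma 5.** *Let $wuy$ and $wuz$ be distinct faces. A path from $y$ to $z$ in the link of $w$ that avoids $u$ has weight greater than $\min(r_w,r_u)/P$.*

*Proof.* Such a path exists only if $w$ is inner. If the bound fails, the path subtends an angle of at most $4/P$ at $w$. Then $wuy$ has angle at least $\pi-4/P$ at $w$, and so at most $4/P$ at $y$. But Lemma 4, with the larger of $w,u$ in the role of $w$, bounds the angle at $y$ below by $1/(2S)-O(\eta)$. ∎

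### Arms

Fix a base vertex $q$. Let $D(y)$ be the least total radius of a path in $G$ from $q$ to $y$, counting both ends. Put
$$a(w)=\min\{D(y):y\text{ is adjacent to }w\}.$$
Fix also $s>0$. Let $\mathbb B$ be the open disk of radius $s$ about $p_q$, with boundary $\Gamma$. Call a vertex $y$ *tiny* if $D(y)\le s/P$, and an edge $e$ *long* if $|e|\ge s/P$. Two adjacent vertices in $\mathbb B$ both have radius at most $3s$.

Suppose $r_w\ge Ps$ and $y$ is a tiny neighbour of $w$. Walk from $y$ along the link of $w$, in either direction, up to the first vertex outside $\mathbb B$. Such a vertex exists: an inner vertex lies in the convex hull of its link, and the link of an outer vertex $w$ ends at vertices of radius $r_w$. We call this walk an *arm* with *owner* $w$ and *root* $y$, and we use the following terms.

- Its *end* is its last vertex, and its *exit point* is the point where it meets $\Gamma$.
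- Its *faces* are those spanned by $w$ and its edges.
- Its *grade* is the minimum of $\sigma_w(e)$ over its long edges, directed away from $y$. It has a long edge because it reaches $\Gamma$.
- Its *angle* $\omega\in[0,\pi]$ is the angle at $p_q$ between the exit point and the point where $yw$ meets $\Gamma$.
- It is *low* if its end has radius at most $\sqrt Q\,r_w$.

The two arms from $y$ form a *visit* of $w$. If several roots give the same portion of the link, we keep only one of them.

The vertices of a visit other than its ends have total radius at most $3ds$, and each has $D\le4ds$. By Lemma 3,
$$\text{the two grades of a visit have sum at least }-1/10.\tag{6}$$

**Lemma 6.** *If no two arms in a family share a face, their angles sum to at most $2\pi$.*

*Proof.* Consider the subgraph induced by the vertices in $\mathbb B$, and let $U$ be its component containing $q$. It contains all tiny vertices, and hence all vertices of arms except their ends.

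The edges leaving $U$ divide $\Gamma$ into arcs. Each face of an arm has exactly two edges leaving $U$. Since $U$ is connected and the drawing is plane, these two edges bound one of the arcs on the side of that face. Different faces give different arcs. The arcs of the faces of one arm concatenate to join the two points that define its angle. ∎

**Lemma 7.** *Consider a low arm of grade $g$ with owner $w$ and root $y$. Choose Cartesian coordinates $(X,Y)$ with origin $p_y$, with $w$ on the negative $Y$-axis, and with the arm starting into $X>0$. Let $\delta$ denote distance to the nearest neighbour of $w$.*

*(a) Every point of the arm in $\overline{\mathbb B}$ satisfies $X\ge0$ and $Y-X\sinh g\ge\delta/2-O(\eta^4s)$.*

*(b) $\omega\ge\beta(g)+\delta/(6Ss)-O(\eta)$, where $\delta$ is evaluated at the exit point.*

*(c) If the end has radius at least $Ps$ and its predecessor is tiny, then $\omega\ge\alpha(g)-O(\eta)$.*

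*Proof.* Write $\beta=\beta(g)$. In the direction $(\sin\psi,-\cos\psi)$, the function $Y-X\sinh g$ has derivative
$$\sin(\psi-\beta)/\sin\beta.\tag{7}$$

(a) The polar angle $\Theta$ about $p_w$, measured from $y$, increases along the arm and stays small in $\overline{\mathbb B}$. Hence $X\ge0$ there.

Let $z$ be a vertex of the arm with $r_z\le P^{1/4}s$. Only the end can fail this condition. Since $r_w\ge Ps$, at $z$ we have
$$|p_z-p_w|-|p_y-p_w|=Y+O(P^{-1/2}s),\qquad r_w\Theta=X+O(P^{-1/2}s).$$
Sum (3) from $y$ to $z$ and use (2). Edges that are not long cause a total error of $O(dSs/P)$. We obtain
$$Y-X\sinh g\ge r_z-O(SP^{-1/2}s)\ge r_z-O(\eta^4s).$$
Linear interpolation proves (a) on every edge between two such vertices.

If the end has radius greater than $P^{1/4}s$, apply Lemma 4 to the last face. The last edge has a direction $\psi$ with $\alpha(g)-O(\eta)\le\psi\le\pi+O(\eta)$. So (7) is at least $1-O(S\eta)\ge1/2$, which proves (a) on this edge too.

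(b) Let $\psi\in[0,\pi]$ be the direction of the exit point from the origin. Then $\omega=\psi+O(1/P)$. By (a) and (7),
$$\sin(\psi-\beta)\ge\big(\delta/(3s)-O(\eta^4)\big)\sin\beta.$$
If $\psi\ge\beta$, the claim follows at once. If $\psi<\beta$, then $\delta/s=O(\eta^4)$. Moreover $\beta-\psi<\pi/2$, since otherwise $\sin(\beta-\psi)\ge\sin\beta$. Thus $\beta-\psi=O(\eta^4)$, and the claim follows again.

(c) Up to $O(1/P)$, $\omega$ is the angle of the last face at its tiny vertex. Apply Lemma 4. ∎

## 4. Proof of the ring lemma

We prove the following statements for every $t>0$.

**I($t$).** For every base vertex, at most two vertices $w$ satisfy $a(w)\le t$ and $r_w\ge Nt$.

**II($t$).** For every base vertex, at most one vertex $w$ satisfies $a(w)\le t$ and $r_w\ge Jt$.

**III($t$).** If $y$ is adjacent to $w$ and $h_w(y)\ge\sqrt\Lambda\,t$, then $r_y\ge t$.

Statement III gives $r_y\ge h_w(y)/\sqrt\Lambda\ge r_w/K$, which is Proposition 2.

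All three statements are vacuous for large $t$. It therefore suffices to prove them at $t$, **assuming that all three hold at every value at least $2t$**. This assumption has the following consequence.

**(U)** *On a link path whose vertices all have radius less than $\sqrt\Lambda\,t$, at most one vertex has static reach at least $t$.*

Indeed, by III($\sqrt\Lambda\,t$) all static reaches on the path are less than $\Lambda t$. Two vertices with static reach in $[t,\Lambda t)$ have the same level. Between them would lie a vertex with static reach at least $\Lambda t$.

### 4.1 Proof of I($t$)

Suppose three vertices violate I($t$). Let $W$ consist of these three and of all vertices $u$ with $a(u)\le P^{42}t$ and $r_u\ge P^{92}t$. By I($P^{42}t$), $|W|\le5$.

There are at most $20$ numbers $D(c)$ for which $c$ forms a face with two members of $W$. Choose $s=P^{2i+1}t$, with $0\le i\le20$, so that none of them lies in $(s/P,Ps)$. Every member of $W$ has radius at least $P^9s$.

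Consider all visits of members of $W$. There are at least three. Call an arm *joined* if its end lies in $W$, and *free* otherwise. The end $u$ of a free arm has $a(u)\le4ds\le P^{42}t$, so $r_u<P^{92}t$. Thus free arms are low.

Suppose an arm of $w$ is joined and has last edge $cu$. Since $D(c)\le4ds<Ps$, the vertex $c$ is tiny. Hence $u$ has an arm with last edge $cw$, which we call the *partner* of the first arm. Distinct arms share a face only if they are partners.

Lemma 7, (4) and (6) give two estimates.

- **(A)** A visit with two free arms has total angle at least $\pi-1/10-O(\eta)$.
- **(B)** A visit with two low arms, at least one of them joined, has total angle at least $\pi+1/(4S)-O(\eta)$.

**Claim.** *If one arm of a visit of $x$ ends at $v\in W$ with $r_v\ge r_x$, then the other arm has nonnegative grade.*

*Proof.* Let $c$ be the predecessor of $v$ on the first arm, so that $H_x(c)=r_x/Q$. Let $e$ be a long edge of the other arm. Then $\lambda(c,e)\le3ds+|e|\le P^2|e|$. By (F1) and (F2), it suffices to show that nothing pushes $\bar e$ at a scale $\tau$ with $|e|/2<\tau<P^2|e|$.

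Suppose $z$ does, and put $T=P^3\tau\ge2t$. The link walk from $c$ through $e$ to $z$ has weight at most $3P^2\tau$. Hence $D(z)$, $a(v)$ and $a(x)$ are all at most $T$.

If the static reach of $z$ exceeds $\tau/2$, then $r_v\ge r_x\ge\Lambda\tau/2\ge JT$, contrary to II($T$). So $z$ has a contact reach exceeding $\tau/2$, due to some vertex $u$. Then $a(u)\le T$ and $\min(r_x,r_u)>Q\tau/2\ge NT$. By I($T$), $u=v$. But then the walk from $c$ to $z$, which is too light to contain $v$, contradicts Lemma 5. ∎

If no arm is joined, (A) applied to three visits contradicts Lemma 6. Otherwise, among the visits with a joined arm, choose a visit $V$ whose owner $v$ has the largest radius. Both its arms are low, so (B) applies to $V$.

Suppose some pair of partners includes no arm of $V$. Of these two arms take one whose owner $x$ has the larger radius. This arm is low. There are two possibilities for the other arm of its visit.

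- It ends at a member of $W$ of radius at least $r_x$. By the Claim and Lemma 7(c), our arm then has angle at least $\pi-O(\eta)$.
- It does not. Then it is low and is not the partner of an arm of $V$, and (B) applies to this visit.

In both cases, adding the arms of $V$ contradicts Lemma 6.

Thus every joined arm belongs to $V$ or is the partner of an arm of $V$. By Lemma 5, no visit has both arms ending at $v$. So every visit containing a partner of an arm of $V$ has a free second arm. By the Claim and Lemma 7(b), that arm has angle at least $\pi/2-O(\eta)$.

If both arms of $V$ are joined, there are two such free arms. Together with $V$ they have total angle greater than $2\pi$. If only one is joined, there is one such free arm and a third visit to which (A) applies. The total is then at least $5\pi/2-1/10-O(\eta)$. Both cases contradict Lemma 6. ∎

### 4.2 Proof of II($t$)

Suppose $v\ne x$ satisfy $a(v),a(x)\le t$ and $r_v\ge r_x\ge Jt$. We choose roots and directions on their links.

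- **Case 1: some face $vxc$ has $D(c)\le M^7t$.** Put $t_0=M^7t$ and use $c$ as the root on both links. Choose the direction away from $x$ on the link of $v$, and away from $v$ on the link of $x$.
- **Case 2: there is no such face.** Put $t_0=t$. On each link take a root with $D\le t$, and choose both directions.

The *position* of a vertex in a chosen direction is the weight of the walk from the root to that vertex. Let $z$ have position $\rho\le M^6t_0$. Then $vxz$ is not a face, except for $z=c$ in Case 1. This follows from Lemma 5 in Case 1 and from the hypothesis in Case 2. Furthermore, I($2\max(\rho,t_0)$) shows that
$$r_u<2N\max(\rho,t_0)\quad\text{for every neighbour }u\notin\{v,x\}\text{ of }z.\tag{8}$$

Mark the vertices that have position at most $M^6t_0$ and static reach at least $t$. By (U), each of the two links has at most one marked vertex. Choose $s_0\in\{Mt_0,M^3t_0,M^5t_0\}$ so that no marked vertex has position in $(s_0/M,Ms_0)$. Then choose $s\in[s_0,2s_0]$ so that
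$$\Gamma\text{ has distance at least }s/(8d)\text{ from every neighbour of }v.\tag{9}$$

Consider the arms in the chosen directions. None of them contains $v$ or $x$, so no two share a face. By (8), each is low and has weight at most $P^{51}s$.

Let $e$ be a long edge of one of these arms. We claim that
$$f_\tau(\bar e)=0\quad\text{for all }\tau\le Ms/P.\tag{10}$$
If $z$ pushes $\bar e$ at such a scale, then $\tau>s/(2P)$. The position $\rho$ of $z$ satisfies $s/P\le\rho\le P^{51}s+2\tau$. Thus $\rho\in(s_0/M,Ms_0)$ and $\rho\le P^{53}\tau$. So $z$ is unmarked, and its static reach is less than $t\le\tau/2$. By (8), its contact reaches are less than $2N\rho/Q\le\tau/2$. This contradiction proves (10).

In Case 1, $c$ has reach at least $Jt/Q\ge Ms/P$ on both links. Hence $F_\tau(e)=1$ at every scale in $[P^{51}s,Ms/P]$. There are at least $m$ such scales, and $F_\tau(e)\ge0$ at all smaller ones. So both arms have grade $L$.

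Add the arm of $v$ consisting of the single edge $cx$. By Lemma 7 and (9), the three angles sum to at least
$$2\beta(L)+\alpha(-L)+\frac1{48dS}-O(\eta)=2\pi+\frac1{48dS}-O(\eta)>2\pi.$$
This contradicts Lemma 6.

In Case 2, let $e,e'$ be long edges on the two arms of one visit. By (10), $F_\tau(\bar e)\le0\le F_\tau(e')$ for $\tau\le Ms/P$. At larger scales, (F3) gives $F_\tau(\bar e)-F_\tau(e')\le4P^{51}s/\tau$. By (F4), the grades of each visit therefore have sum at least $-\eta$.

Now (4), (9) and Lemma 7(b) show that the four angles sum to at least $2\pi+1/(48dS)-O(\eta)$. This again contradicts Lemma 6. ∎

### 4.3 Proof of III($t$)

Suppose $h_w(y)\ge\sqrt\Lambda\,t=J^{3m+4}t$ and $r_y<t$. Take $q=y$. Call a scale $\tau$ of $w$ *clean* if no vertex $u\ne w$ has both $a(u)\le P\tau$ and $r_u\ge\sqrt Q\,\tau$.

**Step 1: each interval $[J^{3i+1}t,J^{3i+3}t]$, $0\le i\le m$, contains a clean scale.**

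Let $\tau$ be the largest scale in the interval, and suppose $u$ witnesses that it is not clean. Since $a(w)<t$, statement II($\tau/J$) gives $a(u)>\tau/J$. So the scale $\tau'$ with $P\tau'<a(u)\le P^2\tau'$ lies in the same interval. A witness $u'$ that $\tau'$ is not clean would differ from $u$. Then $w,u,u'$ would violate I($P^2\tau'$). Hence $\tau'$ is clean.

**Step 2: the link of $w$ forms a narrow notch at $y$.**

Let $s$ be a clean scale in the first interval, and consider the visit of $w$ rooted at $y$. Its ends have radius less than $\sqrt Q\,s$. So its arms are low and have weight at most $Qs$.

Let $e$ be a long edge of either arm. At every scale $\tau\in[Qs,J^{3m+3}t]$, the vertex $y$ gives $f_\tau(e)=1$, and so $F_\tau(e)\ge0$.

Suppose such a scale is clean and $z$ pushes $\bar e$. The link walk from $y$ through $e$ to $z$ has weight at most $3\tau<\sqrt\Lambda\,t$. It cannot cover the whole link, so $z\ne y$. By (U), the static reach of $z$ is less than $t$. By cleanness, its contact reaches are less than $\tau/\sqrt Q$. Thus $H_w(z)\le\tau/2$, a contradiction. Hence $F_\tau(e)=1$ at every clean scale in this range.

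Step 1 supplies $m$ such scales, so the process defining $\sigma_w(e)$ has value $L$ after the scales $\tau\ge Qs$. At most $202$ later scales affect it. Both grades $g$ are therefore at least $L-1/10$, and $\sinh g\ge S/2$.

Use the coordinates of Lemma 7 for one of the arms. By part (a) of that lemma, the portion of the visit in $\mathbb B$ lies in the half-strip
$$\Sigma=\{|X|\le4s/S,\ Y\ge-s/S\}.$$
The visit divides $\mathbb B$ into two regions. The set $\mathbb B\setminus\Sigma$ is connected and meets the edge $yw$, so it lies in the region facing $w$. The other region is therefore contained in $\Sigma$. At a vertex of the visit inside $\mathbb B$, the only edge entering the region facing $w$ is the edge to $w$. Consequently:

**(★)** *A path in $G-w$ that starts at a vertex of the visit inside $\mathbb B$ stays in $\Sigma$ until it first leaves $\mathbb B$.*

**Step 3: the notch has no room for its vertices.**

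Put $\kappa=s/(20d)$. Each arm reaches $\Gamma$, so it contains a vertex of radius at least $\kappa$. Let $z$ be the first such vertex on one arm, and let $z'$ be its predecessor. Then $r_{z'}<\kappa\le r_z<\sqrt Q\,s$, and $z'$ is within $s/6$ of the origin. Since $r_z<r_w/P<1$, the vertex $z$ is inner.

By (1), every vertex $u$ of radius less than $\sqrt Q\,s$ satisfies
$$|b_u|\le P^{-99}s.\tag{11}$$

Let $o$ be the point of the edge $z'z$ at distance $r_z-\kappa/2$ from $p_z$. Its distance from $p_{z'}$ lies between $\kappa/3$ and $2\kappa$. Both $o$ and $p_{z'}$ lie in $\Sigma$, whose width is $160\kappa/d$. So the edge $z'z$ makes an angle of $O(1/d)$ with the vertical.

This edge is long, so (2), (3) and Step 2 give $|p_z-p_w|\ge|p_{z'}-p_w|-O(P^{-99}s)$. Hence the edge points upwards from $z'$ to $z$.

Let $I$ be the horizontal cross-section of $\Sigma$ through $o$. Every point of $I$ is within $r_z-\kappa/4$ of $p_z$. The part $\Sigma^-$ of $\Sigma$ below $I$ is contained in $\mathbb B$ and contains $z'$.

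The link of $z$ with $w$ removed is a path starting at $z'$. We show by induction that it stays in $\Sigma^-$. Suppose it does so up to $u$, and let $uu'$ be its next edge. Then $r_u\le3s$ and $D(u)\le7ds$. By cleanness, (11) applies to $u'$ as well as to $u$ and $z$.

Up to an error of $O(P^{-99}s)$, every point of $uu'$ is within $r_u$ of $p_u$ or within $r_{u'}$ of $p_{u'}$. By (2), it is therefore at distance at least $r_z-O(P^{-99}s)$ from $p_z$. So the edge misses $I$, and by (★) it stays in $\Sigma^-$.

Thus all neighbours of $z$, including $w$, lie strictly below $z$. This is impossible for an inner vertex. This proves III($t$) and completes the proof of Proposition 2. ∎

## 5. Existence of deformed packings

**Lemma 8.** *In a $P$-packing, every angle of every face is at least $K^{-3}$.*

*Proof.* Let $uyw$ be a face whose largest angle is at $y$, and let $\theta,\theta'$ be its other angles. Put
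$$E=|p_u-p_y|+|p_y-p_w|-|p_u-p_w|.$$
Projecting onto $uw$ and using Proposition 2 gives $E\le3Kr_y(\theta+\theta')$. On the other hand, (1)–(3) give $E\ge r_y-2SKr_y(\theta+\theta')$. Hence $\theta+\theta'\ge1/(5SK)$.

Both $\theta$ and $\theta'$ are acute, and the side lengths differ by factors of at most $2K$. By the law of sines, every angle is at least $1/(40SK^2)\ge K^{-3}$. ∎

We use two classical results.

**Circle packing theorem** [8, 14]. There is a configuration with $|p_u-p_w|=r_u+r_w$ for every edge. The three outer radii are made equal by a Möbius transformation.

**Brouwer degree** (see [2]). Let $\Phi_P:\mathcal X\to\mathbb R^k$ be a continuous family of maps on an open set $\mathcal X\subset\mathbb R^k$, with $P$ in a compact interval. Suppose $\{(P,x):\Phi_P(x)=0\}$ is compact. If one of the maps has exactly one zero, and is smooth with invertible derivative there, then every map in the family has a zero.

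**Proposition 9.** *A $P$-packing exists for every $P\ge d^{100}$.*

*Proof.* The graph has $3n-6$ edges. Let $\Phi_P:\mathcal X\to\mathbb R^{3n-6}$ record the differences between the two sides of (2). It is jointly continuous in $P$ and the configuration, because locally only finitely many scales contribute to each $\sigma_w(e)$. Let $\Phi_\infty$ be the corresponding map with all $b_w=0$.

*Compactness.* Let $P$ range over a compact interval. In all $P$-packings the positions and radii are bounded. The radii and face angles are bounded away from zero, by Proposition 2 and Lemma 8. In a limit of such drawings no face degenerates, so the limit is again a configuration. Hence the zero set is compact.

*The map $\Phi_\infty$.* It has a zero by the circle packing theorem. We recall the standard proof that this zero is unique and nondegenerate. In a triangle of tangent disks $u,v,w$, the angle $\theta$ at $u$ satisfies
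$$\tan^2\frac\theta2=\frac{r_vr_w}{r_u(r_u+r_v+r_w)}.$$
It is invariant under scaling and has positive partial derivatives in $r_v$ and $r_w$. The angles at each inner vertex sum to $2\pi$.

Hence, for two zeros with radii $r$ and $r'$, a maximum or minimum of $r'_u/r_u$ at an inner vertex is shared by all its neighbours. The outer radii agree, so $r=r'$, and then the positions agree too. For a vector $(\dot p,\dot r)$ in the kernel of the derivative, the same argument applied to $\dot r_u/r_u$ gives $\dot r=0$. Rigidity of triangles and our normalisation then give $\dot p=0$.

*Large $P$.* We claim that the radii of $P$-packings stay bounded away from zero as $P\to\infty$. Otherwise, take a sequence along which all radii converge and the set $A$ of vertices with limiting radius zero is nonempty. All vertices of $A$ are inner.

By (1) and (2), each edge $e$ has length $(1+o(1))|e|$. So in every face meeting $A$, the sum of the angles at vertices of $A$ tends to $\pi$. If $k$ faces meet $A$, this gives $2\pi|A|=\pi k$. But summing the same angles in any one drawing gives $2\pi|A|<\pi k$, because some face meets both $A$ and its complement. This proves the claim.

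Choose $c>0$ smaller than all radii of the ordinary circle packing and of all $P$-packings with $P$ large. By (F1), for sufficiently large $P$ we have $\Phi_P=\Phi_\infty$ on the open set where all radii lie in $(c,4)$. This set contains all zeros of both maps. So $\Phi_P$ has exactly one zero, and that zero is nondegenerate. The degree principle now gives a zero for every $P\ge d^{100}$. ∎

## 6. Proof of Theorem 1

We first reduce to triangulations by a standard construction (compare [11]). Add vertices and edges so that the graph is connected and has at least three vertices, raising degrees by at most two. In each region of a plane embedding, with boundary walk $v_1\dots v_k$, insert a new cycle $u_1\dots u_k$. Join $u_i$ to $v_i$ and $v_{i+1}$, and triangulate the empty side of the new cycle in a zigzag. The result is a simple triangulation of maximum degree at most $3d+6$. By enlarging $C$, we may also assume that $d$ is large.

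Take a $P$-packing with $P=d^{100}$, so that $K=\exp(O(\log^4d))$. We round it to nested grids as in [7]. For each vertex $v$, let $\gamma_v$ be the integer power of two with
$$\tfrac12K^{-6}r_v<\gamma_v\le K^{-6}r_v,$$
and move $p_v$ to a nearest point of $\gamma_v\mathbb Z^2$.

Consider a face whose largest radius is $R$. By Proposition 2 and Lemma 8, its altitudes are at least $R/(2K^4)$. Its vertices move by at most $RK^{-6}$. So no face degenerates when the vertices move linearly to their new positions, and neither does the outer triangle. The drawing therefore remains crossing-free.

Every edge at $v$ now has length between $r_v/2$ and $3Kr_v$. This proves assertion 2.

Let $uv$ be an edge with $r_v\le r_u$. Both its endpoints lie in $\gamma_v\mathbb Z^2$. So its vector is $\gamma_v$ times an integer vector of length at most $6K^7$. There are $O(K^{14})$ such vectors, which proves assertion 3.

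Finally, two nonparallel integer vectors have determinant at least $1$ in absolute value. Hence two edges with a common endpoint either point in opposite directions or form an angle whose sine is at least $(6K^7)^{-2}$. This proves assertion 1. Deleting the added vertices and edges preserves all three assertions. ∎
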